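\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Spatial chaos and traveling waves]{Spatial chaos and exponentially many traveling waves for the Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the line, the stationary Allen-Cahn equation is integrable. We prove that in the plane it is chaotic: the bounded solutions of $\Delta u+u-u^3=0$ have positive topological entropy per unit area. On a large square torus the number of distinct solutions is at least exponential in the area. In a channel with this cross section, the same is true of the number of traveling fronts with any given positive speed.
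\end{abstract}

\maketitle

\section{Introduction}

Let $T_R=\R^2/R\Z^2$ and let $(x,y)\in\R\times T_R$, a channel with square cross section and periodic lateral conditions. We consider the Allen-Cahn equation \cite{AC}
\begin{equation}\label{ac}
u_t=u_{xx}+\Delta_y u+u-u^3 .
\end{equation}
A traveling front with speed $c>0$ is a solution $u(x-ct,y)$ whose profile is bounded, satisfies
\begin{equation}\label{te}
u_{xx}+cu_x+\Delta_yu+u-u^3=0,
\end{equation}
and has two different limits as $x\to\pm\infty$. With $W(v)=\frac14(1-v^2)^2$, these limits solve
\begin{equation}\label{b}
\Delta v=W'(v)\quad\text{in }\R^2,
\end{equation}
and they are critical points of $J[v]=\int_{T_R}\bigl(\frac12|\nabla v|^2+W(v)\bigr)\,dy$.

Monotone fronts in channels are well understood \cite{BN,Ve}. Chen and Coti Zelati \cite{CC} used the Krasnoselski genus to obtain fronts, expected to oscillate, under Dirichlet conditions. For each speed below a threshold they find a pair $\pm u$ of fronts, assuming that the cross section has finitely many steady states. This leads to the question of how many oscillating steady states and fronts there are. On an interval the number of steady states is proportional to the length, and the genus finds all of them. In two dimensions the genus gives one min-max level for each eigenvalue of $-\Delta$ below $1$, a number proportional to the area. We show that there are exponentially many solutions.

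Let $\mathcal N(\delta,R)$ be the largest number of bounded solutions of \eqref{b} whose mutual distances in $L^\infty([0,R]^2)$ are at least $\delta$. The topological entropy of the action of translations on these solutions is
\[
h_{\rm top}=\lim_{\delta\to0}\limsup_{R\to\infty}R^{-2}\log \mathcal N(\delta,R).
\]

\begin{theorem}\label{main}
There are $h,\delta_0,R_0>0$ such that the following statements hold for all $R\ge R_0$.
\begin{enumerate}
\item[(i)] Equation \eqref{b} has at least $\ee^{hR^2}$ solutions $v_j$ on $T_R$ such that
\[
\inf_{z\in\R^2}\norm{v_i-v_j(\cdot+z)}_{L^\infty}\ge\delta_0\qquad(i\ne j).
\]
The kernel of $J''[v_j]$ has the basis $\partial_1v_j,\partial_2v_j$.
\item[(ii)] For every $c>0$, each $v_j$ is a limit of a traveling front of \eqref{ac} with speed $c$. Hence there are at least $\frac12\ee^{hR^2}$ fronts with speed $c$, no two of which are translates of each other.
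\item[(iii)] $h_{\rm top}\ge h$.
\end{enumerate}
\end{theorem}

Bounded solutions of \eqref{b} satisfy $|v|,|\nabla v|\le1$, so $\mathcal N(\delta_0,R)\le\ee^{CR^2}$. The order of the exponent in (i) is therefore optimal.

For scalar elliptic equations, chaotic families of solutions are usually obtained from coefficients that vary in space \cite{An,CR,RS}. The hypotheses used there rule out translation invariance. For homogeneous problems, chaos is known for certain systems \cite{ABC} and for time dependent solutions of Ginzburg-Landau equations \cite{TZ}. Min-max multiplicity results on closed manifolds are given in \cite{GG}. For \eqref{b} itself there is a detailed theory of solutions with finitely many ends \cite{DKP,DKPW,KLP,KLPW}, which come in finite dimensional families. To our knowledge, neither positive entropy nor a count exponential in the area was known for \eqref{b}.

That hyperbolic steady states force fronts of every speed is known from \cite{FSV,BBV}. Part (ii) follows from (i) by a version of that argument for critical manifolds.

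We begin in Section \ref{sec_pre} with known results. Section \ref{sec_glue} constructs solutions near a large planar graph, in the spirit of the end-to-end construction of \cite{KLPW}, with estimates that do not depend on the number of vertices. In Section \ref{sec_two} we find two different nondegenerate solutions with the same eight asymptotic directions. Section \ref{sec_net} provides a rigid periodic graph, in each cell of which either of the two can be inserted. Since nothing pins the graph, these choices create a long range strain. Section \ref{sec_sel} shows that the strain stays uniformly small for exponentially many choices. The theorem is proved in Section \ref{sec_lim}.

The proof uses a special feature of the quartic potential, the internal mode of its one dimensional transition layer. The role of this mode in kink collisions is familiar in physics \cite{CSW}. For the integrable sine-Gordon potential, solutions with $2k$ ends have $k$ independent bounded Jacobi fields \cite{LW}, and our building blocks do not exist. We do not treat Dirichlet conditions, or entropy per unit volume in higher dimensions.

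\section{Preliminary}\label{sec_pre}

Let $H(t)=\tanh(t/\sqrt2)$ and $\sigma=\int H'^2\,dt=2\sqrt2/3$. The operator $\mathcal A=-\partial_t^2+W''(H)$ has spectrum
\[
\{0\}\cup\{\omega^2\}\cup[2,\infty),\qquad \omega=\sqrt{3/2}<1.23 .
\]
Its eigenfunctions are $H'$ and the internal mode $\psi$, the positive multiple of $H(t)/\cosh(t/\sqrt2)$ with $\norm\psi_{L^2}=1$. If $B=\partial_t+\sqrt2H$, then
\begin{equation}\label{fact}
B^*B=\mathcal A,\qquad BB^*=-\partial_t^2+1+H^2\ge1 .
\end{equation}

Bounded solutions of \eqref{b} satisfy $|u|\le1$ and Modica's inequality $|\nabla u|^2\le2W(u)$ \cite{Mo}. If a solution in $B_r(y)$ is uniformly close to $\pm1$, then $W''(\pm1)=2$ and the maximum principle give
\begin{equation}\label{bulk}
|u(y)\mp1|\le C\ee^{-1.4r}.
\end{equation}
The same bound holds for the derivatives of $u$.

The tensor $\mathcal T=(\frac12|\nabla u|^2+W(u))I-\nabla u\otimes\nabla u$ satisfies
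\begin{equation}\label{div}
\operatorname{div}\mathcal T=(-\Delta u+W'(u))\nabla u .
\end{equation}
The \emph{flux} through a curve with unit normal $n$ is the vector $\int\mathcal Tn$. For the layer $H$ along a line with direction $\tau$, the flux through a transversal line is $\sigma\tau$.

A \emph{junction} is a bounded solution $U$ of \eqref{b} with $2k\ge4$ ends, in the following sense. There are distinct unit vectors $\tau_1,\dots,\tau_{2k}$ and signed distances $t_i$ to lines parallel to $\tau_i$, such that $U-H(t_i)$ decays exponentially in $|y|$ in the sector of directions nearest to $\tau_i$. By \eqref{div} the directions are \emph{balanced}, that is, $\sum\tau_i=0$. Balanced tuples form a manifold of codimension two.

A \emph{Jacobi field} of $U$ is a solution of $-\Delta\varphi+W''(U)\varphi=0$. We call $U$ \emph{regular} if all its bounded Jacobi fields are combinations of $\partial_1U$ and $\partial_2U$.

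The next proposition is taken from \cite[Section 2]{KLP}, together with the exponential asymptotics and the moduli space theory of \cite[Theorems 2.1 and 2.2]{DKP}.

\begin{proposition}\label{klp}
The junctions with four ends that are even in both variables form a smooth one dimensional manifold. The angle between consecutive ends is a smooth function on it, and takes every value in $(0,\pi)$. A tangent vector is a Jacobi field, whose behavior at the ends is obtained by differentiating the layers $H(t_i)$. None of these junctions has a nonzero exponentially decaying Jacobi field.
\end{proposition}

\section{Gluing framework}\label{sec_glue}

A \emph{net} is a connected planar graph $G$, whose edges are segments or rays, such that at every vertex the directions are balanced and their number is even and at least four. We consider finite nets whose rays have distinct directions, and locally finite doubly periodic nets without rays. The faces are convex. We give them signs $\mathbf s=\pm1$ that alternate across the edges.

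Fix a finite set $\mathcal U$ of regular junctions. Assign to each vertex $p$ some $U_p\in\mathcal U$ that has the directions and signs of $G$ at $p$. We construct solutions near $LG$ for large $L$.

If $G$ is periodic, all cut-off functions are chosen equivariantly. The assignment and the quantities $\xi,\rho,\Lambda,\phi,f$ below are then assumed periodic under some sublattice. Constants may depend on $G$ and $\mathcal U$, but not on $L$, the assignment or the sublattice.

Orient each segment $e$ from $p$ to $p'$, and each ray away from its vertex $p$. Let $\tau_e$ be its direction and $\nu_e$ the unit normal pointing to the positive face. Write $y=Lp+s\tau_e+t\nu_e$. For a segment put $w_e=p'-p$ and $m=\min(s,L|w_e|-s)$. For a ray put $m=s$.

Fix $c_1>0$ so small that the sets $\{|t|\le4c_1m\}$ meet only at vertices, and let $D_e=\{|t|\le2c_1m\}$. Choose a uniformly Lipschitz function $d$ that is comparable to the distance from the vertices of $LG$ and equals $m$ on each $D_e$. Let $\chi_e$ be a cut-off function supported in $D_e\cap\{m\ge2\}$, equal to $1$ on $\{|t|\le c_1m,\ m\ge3\}$, with $|\nabla^j\chi_e|\le C_j(1+d)^{-j}$. On the first and last third of a segment, and on a ray, we take it independent of $L$ in coordinates centered at the vertex. Then
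\begin{equation}\label{away}
d(y)\le C(1+\dist(y,LG))\quad\text{outside }\textstyle\bigcup_e\{\chi_e=1\}.
\end{equation}

Let $A_{p,e}$ be the point nearest to $Lp$ on the asymptotic line of $U_p(\cdot-Lp)$ that corresponds to $e$. The \emph{axis} of $e$ is the line through $A_{p,e}$ and $A_{p',e}$, or the asymptotic line itself if $e$ is a ray. Let $(s_e,t_e)$ be orthonormal coordinates along and across the axis, which differ from $(s,t)$ by $O(1)$ on $D_e$. Set
\[
\bar U=\mathbf s+\sum_e\chi_e\,(H(t_e)-\mathbf s),\qquad
\bU=\bar U+\sum_p\zeta_p\,\bigl(U_p(\cdot-Lp)-\bar U_p\bigr).
\]
Here $\zeta_p$ cuts off at a small multiple of $L$ from $Lp$, and $\bar U_p$ is defined like $\bar U$, with the asymptotic lines of $U_p(\cdot-Lp)$ in place of the axes. The function $\bU$ is smooth, and $\bU(Lp+\cdot)\to U_p$ locally as $L\to\infty$.

For a small fixed $\delta>0$, let $\bX$ and $\bY$ be the spaces with norms
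\[
\sup_y\ee^{\delta d(y)}\norm{\phi}_{C^{2,1/2}(B_1(y))},\qquad
\sup_y\ee^{\delta d(y)}\norm{f}_{C^{0,1/2}(B_1(y))}.
\]
The error $E=-\Delta\bU+W'(\bU)$ and its derivatives are $O(\ee^{-2\delta d})$, and they tend to zero where $d$ is bounded. So $E$ and $\nabla E$ tend to zero in $\bY$.

We now move the vertices to $P_p=L(p+q_p)$. The \emph{strain} $\xi$ consists of the vectors $\xi_e=(Dq)_e:=q_{p'}-q_p$ for the segments, and of an angle $\xi_e$ for each ray. We also use real parameters $\rho_{p,e}$. Families of parameters carry the supremum norm.

Let $\Phi_e$ be the affine map that sends $A_{p,e}$ to $A_{p,e}+Lq_p+\rho_{p,e}\nu_e$ for each endpoint $p$, and sends the unit normal of the axis to the unit normal of its image. For a ray, $\Phi_e$ is to be a rigid motion with angle $\xi_e$. Take a smooth partition of unity $\eta_p$ with $\eta_p=1$ near $p$. The $\eta_p$ have compact support in the periodic case and are constant near infinity in the finite case. Put
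\[
\Psi(y)=y+L\sum_p\eta_p(y/L)q_p,\qquad \Phi=\Psi+\sum_e\chi_e(\Phi_e-\Psi).
\]
On $D_e$ we have $|\Phi_e-\Psi|\le C(|\xi|(1+d)+|\rho|)$. Hence $\nabla\Phi-I$ and its derivatives are $O(|\xi|+|\rho|)$, and $\Phi$ is a diffeomorphism for small $\xi,\rho$. It is a translation on each $B_1(Lp)$.

Let $g$ be the pullback of the Euclidean metric by $\Phi$. At each point it depends smoothly on boundedly many nearby components of $(\xi,\rho)$. Where $\chi_e=1$,
\begin{equation}\label{flat}
\Delta_g=k_e\partial_{s_e}^2+\partial_{t_e}^2
\end{equation}
with a constant $k_e$ close to $1$.

Junctions are analytic and not one dimensional. So there is $Z\in C_0^\infty(B_1;\R^2)$ such that $\int\nabla U\otimes Z$ is invertible for all $U\in\mathcal U$. Let $Z_p=Z(\cdot-Lp)$.

In the next lemma $\varpi$ is either $1$ or, for a periodic net, $\ee^{-|y-y_0|/L}$. A subscript $\varpi$ means that this extra weight is inserted in a norm.

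\begin{lemma}\label{lin}
Let $L$ be large, let $\xi$, $\rho$ and $\phi\in\bX$ be small, and set $\mathcal L=-\Delta_g+W''(\bU+\phi)$. If $f\in\bY$, every bounded solution of
\begin{equation}\label{lineq}
\mathcal L\varphi=f+\sum_p\Lambda_p\cdot Z_p,\qquad \int\varphi Z_p=0\quad\text{for all }p
\end{equation}
has the form $\varphi=\varphi_0+\sum_e\chi_eb_e(s_e)H'(t_e)$. Here $b_e$ is affine, constant on rays, and
\[
\norm{\varphi_0}_{\bX,\varpi}+\sup_e\sup_{D_e}\varpi|b_e|+\sup_p\varpi(Lp)|\Lambda_p|\le C\norm f_{\bY,\varpi}.
\]
If $\xi,\rho,\phi$ vanish, a bounded solution $(\varphi,\Lambda)$ exists.
\end{lemma}

\begin{proof}
We also allow $\mathcal L+\lambda$ in place of $\mathcal L$, with small $\lambda\ge0$. Let
\[
M=\sup\varpi|\varphi|+\sup_p\varpi(Lp)|\Lambda_p|+\norm f_{\bY,\varpi}.
\]

\emph{Step 1.} The potential exceeds $3/2$ outside a fixed neighborhood of $LG$. The maximum principle gives
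\[
\varpi|\varphi|\le CM\bigl(\ee^{-\delta d}+\ee^{-\dist(y,LG)/2}\bigr).
\]
By \eqref{away} and Schauder estimates, $\varphi$ and its first two derivatives are $O(M\ee^{-\delta d}/\varpi)$ outside $\bigcup\{\chi_e=1\}$. So by \eqref{flat}, $w=\chi_e\varphi$ satisfies in the whole plane
\[
(-k_e\partial_{s_e}^2+\mathcal A+\lambda)w=\tilde f,\qquad \varpi|\tilde f|\le CM\ee^{-\delta d}\mathbf 1_{D_e}.
\]

Write $w=\beta(s_e)H'(t_e)+w^\perp$, with $w^\perp$ orthogonal to $H'$ in $t_e$. If $\Pi$ is the projection on $H'$, then $-k_e\partial_{s_e}^2+\mathcal A+\lambda+\Pi\ge1$. This operator stays invertible after conjugation by an exponential weight with small rate. Hence $\varpi|w^\perp|\le CM\ee^{-\delta d}$ on $D_e$.

The function $\beta$ is bounded, vanishes at the vertices up to a bounded shift of $s_e$, and solves $-k_e\beta''+\lambda\beta=\sigma^{-1}\int\tilde fH'\,dt_e$. Therefore
\begin{equation}\label{green}
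\sup|\beta|\le C\int(1+d)|\tilde f|H'(t_e)\,dy .
\end{equation}
If $\lambda=0$, let $b_e$ be the tangent line to $\beta$ at the middle of a segment, or the limit of $\beta$ on a ray. Two integrations give $\varpi|\beta-b_e|\le CM\ee^{-\delta d}$. This proves the decomposition, with $CM$ on the right of the estimate.

\emph{Step 2.} We claim that $M\le C\norm f_{\bY,\varpi}$. If not, there is a sequence with $L\to\infty$, $M=1$, and $\xi,\rho,\phi,\lambda,\norm f_{\bY,\varpi}\to0$. Around any sequence of vertices $p$, a subsequence of $\varpi(Lp)(\varphi,\Lambda_p)$ converges to a bounded solution of
\[
-\Delta\varphi_*+W''(U)\varphi_*=\Lambda_*\cdot Z,\qquad\int\varphi_*Z=0,\qquad U\in\mathcal U .
\]
Multiply by $\nabla U$ times a radial cut-off function at scale $r$. The commutator terms are $O(1/r)$, since on the annulus $\int|\nabla U|=O(r)$ and the radial derivative of $\nabla U$ has bounded integral. Thus $\Lambda_*=0$. Since $U$ is regular, $\varphi_*=0$.

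It follows that $\varpi\varphi$, $\varpi\Lambda$ and $\varpi\tilde f$ tend to zero uniformly where $d$ is bounded. Step 1 and \eqref{green} now give $M\to0$, a contradiction.

\emph{Step 3.} On a torus, \eqref{lineq} is a Fredholm problem of index zero, so Step 2 gives existence. For a finite net, the limits of $\mathcal L$ at infinity are nonnegative operators. So the same argument applies to $\mathcal L+\lambda\colon H^2\to L^2$ for $\lambda>0$, and we let $\lambda\to0$.
\end{proof}

Fix a point in each bounded face of $G$, and use the point at infinity along the bisector in each unbounded face. Scale these points by $L$. For an edge $e$, join the points of the two adjacent faces by a path that crosses $e$ far from the vertices, at the midpoint if $e$ is a segment. Given a function $u$, let $F_e$ be its flux through the image of this path under $\Phi$, in the direction of $e$. We write $F_{p,e}=\pm F_e$ for the flux directed away from $p$.

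\begin{proposition}\label{glue}
For large $L$ and small $\xi$ there are $\phi\in\bX$, $\rho$ and $\Lambda$, smooth in $\xi$ and tending to zero as $L\to\infty$ and $\xi\to0$, such that $u=(\bU+\phi)\circ\Phi^{-1}$ solves
\[
-\Delta u+W'(u)=\sum_p\Lambda_p\cdot Z(\cdot-P_p).
\]
They have the following properties.
\begin{enumerate}
\item[(a)] On a ray, $F_e$ is $\sigma$ times the rotated direction. On a segment, $F_e/\sigma$ differs by an amount exponentially small in $L$ from the direction of
\[
L(w_e+\xi_e)+(r_e+\rho_{p',e}-\rho_{p,e})\nu_e,
\]
where $r_e$ is determined by the asymptotic lines of $U_p$ and $U_{p'}$.
\item[(b)] On a segment, $\mathcal R_e=F_e-\sigma\frac{w_e+\xi_e}{|w_e+\xi_e|}$ is $O(1/L)$. For two assignments and two strains,
\[
|\mathcal R_e-\mathcal R_e'|\le\frac CL\Bigl(\sum_{e'}\ee^{-\dist(e,e')}|\xi_{e'}-\xi'_{e'}|+\sum_{U_p\ne U_p'}\ee^{-\dist(e,p)}\Bigr).
\]
\item[(c)] The function $u$ solves \eqref{b} if and only if
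\begin{equation}\label{bal}
\sum_{e\ni p}F_{p,e}=0\quad\text{for all }p.
\end{equation}
Suppose that this holds, and that the linearization of \eqref{bal} in $q$, with the directions of the rays fixed, has only constant solutions. Then the bounded Jacobi fields of $u$ are combinations of $\partial_1u,\partial_2u$. For a periodic net, this statement refers to any fixed torus on which $u$ is defined.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bX_0\subset\bX$ be defined by $\int\phi Z_p=0$ for all $p$, and $\phi=\partial_s\phi=0$ at the midpoints of the segments of $LG$. For $\phi\in\bX_0$ set
\[
\mathcal F(\phi,\rho,\Lambda;\xi)=-\Delta_g(\bU+\phi)+W'(\bU+\phi)-\sum_p\Lambda_p\cdot Z_p .
\]
By \eqref{flat}, $H(t_e)$ is an exact solution where $\chi_e=1$, for all $\xi$ and $\rho$. With \eqref{away}, this shows that $\mathcal F$ is a smooth map into $\bY$, with uniformly bounded first and second derivatives near $0$. Also $\mathcal F(0)=E$. The derivative at $0$ in $(\phi,\rho,\Lambda)$ is
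\[
\mathcal L\varphi-\sum_p\dot\Lambda_p\cdot Z_p+\dot\Phi\cdot\nabla E,\qquad \varphi=\dot\phi-\dot\Phi\cdot\nabla\bU .
\]
The last term has norm $o(1)|\dot\rho|$.

Up to a term of size $C|\dot\rho|$ in $\bX$, which vanishes near the midpoints, $\dot\Phi\cdot\nabla\bU$ equals $\sum\chi_eb_e(s_e)H'(t_e)$. Here $b_e$ is affine, with end values $(1+o(1))\dot\rho_{p,e}$. So each $\varphi$ as in Lemma \ref{lin} comes from a pair $(\dot\phi,\dot\rho)$ with $\dot\phi\in\bX$.

The midpoint conditions are met by a unique further change of $b_e$. The value and slope of this change at the midpoint are at most $C\ee^{-\delta L|w_e|/2}\norm{\dot\phi}_{\bX}$. The change is therefore at most $C\ee^{-\delta m}\norm{\dot\phi}_{\bX}$ along the edge. By Lemma \ref{lin}, the derivative of $\mathcal F$ is an isomorphism with uniformly bounded inverse, also with the weights $\varpi$. The contraction principle gives $(\phi,\rho,\Lambda)$.

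The value of $\mathcal F$ at a point involves only data within distance $CL$. Subtracting the equations for two sets of data, and absorbing the small nonlinear terms, we get
\[
\norm{(\phi-\phi',\rho-\rho')}_\varpi\le C\norm{\xi-\xi'}_\varpi+C\sup_{U_p\ne U_p'}\varpi(Lp).
\]
On the path defining $F_e$ for a segment, $u$ differs from the layer $H(t_e)\circ\Phi_e^{-1}$, continued by $\pm1$, by an amount exponentially small in $L$. The same holds for the derivatives of this difference with respect to $(\phi,\rho,\xi)$. For a ray the path can be moved to infinity. This gives (a), and the last inequality gives (b).

By \eqref{div}, $\sum_{e\ni p}F_{p,e}=\bigl(\int\nabla u\otimes Z(\cdot-P_p)\bigr)\Lambda_p$, and this matrix is invertible. So \eqref{bal} means $\Lambda=0$.

Finally, let $\varphi$ be a bounded Jacobi field of $u$. The derivative $\dot u$ of $u$ along $\dot q$ is bounded. As $\int uZ(\cdot-P_p)$ does not depend on $q$,
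\[
\int\dot u\,Z(\cdot-P_p)=-L\int(\dot q_p\cdot\nabla u)\,Z(\cdot-P_p).
\]
We can thus choose $\dot q$ so that $(\dot u-\varphi)\circ\Phi$ solves \eqref{lineq} with $f=0$ and multipliers $\dot\Lambda$. Lemma \ref{lin} gives $\varphi=\dot u$ and $\dot\Lambda=0$. Then $\dot q$ is constant, and $\varphi$ comes from a translation.
\end{proof}

\begin{lemma}\label{open}
If $U$ is regular, every balanced tuple close to its directions belongs to a regular junction whose asymptotic lines are close to those of $U$. The set $\Theta\subset(0,\pi)$ of angles of regular junctions with four ends is open and has full measure.
\end{lemma}

\begin{proof}
The first statement is Proposition \ref{glue} for a net with one vertex. It implies that $\Theta$ is open.

By Proposition \ref{klp} and Sard's theorem, almost every angle is attained at some $U$ where the angle has nonzero derivative. Step 1 of the proof of Lemma \ref{lin} does not use regularity. It shows that a bounded Jacobi field of $U$ converges exponentially to $b_iH'(t_i)$ on the $i$th end. By Proposition \ref{klp}, the field is determined by $b\in\R^4$.

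Rotation and the change of angle give two Jacobi fields that grow linearly along the ends, with independent vectors of slopes. Green's formula shows that $b$ is orthogonal to both vectors. So the bounded Jacobi fields form a space of dimension at most two.
\end{proof}

\section{Two junctions with the same directions}\label{sec_two}

We first show that the internal mode makes two nearly perpendicular crossings on a common layer attract each other. Let $\ell\le\infty$, $m=\min(s,\ell-s)$ and
\[
D=\{(s,t): m\ge m_0,\ |t|\le\tfrac{15}{16}m\}.
\]
Consider solutions of $\Delta u=W'(u)$ in $D$ that satisfy, with fixed constants,
\begin{equation}\label{hyp}
|u-H(t)|\le C\ee^{-\delta m},\qquad|1-u^2|\le C\ee^{-1.4|t|}.
\end{equation}
Let $I_s$ be the cross section $\{s\}\times\{|t|\le\frac{13}{14}m\}$.

\begin{lemma}\label{edge}
{\rm(a)} If $\ell=\infty$, there is a number $a(u)$ such that $u_s=a(u)\ee^{-\omega s}\psi+o(\ee^{-\omega s})$ in $L^2(I_s)$.

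{\rm(b)} If $\ell$ is finite and large, the flux $F$ through $I_{\ell/2}$ satisfies $|F|=\sigma+O(\ee^{-\omega\ell})$. Suppose that, along a sequence with $\ell\to\infty$, $u(s,t)$ and $u(\ell-s,t)$ converge locally to $u_1$ and $u_2$. Then
\[
\ee^{\omega\ell}(|F|-\sigma)\to2a(u_1)a(u_2).
\]
\end{lemma}

\begin{proof}
Interior estimates extend \eqref{hyp} to derivatives. By \eqref{div}, the flux through $I_s$ is $F+O(\ee^{-2.6m})$, where $F=(\sigma,0)$ if $\ell=\infty$. For finite $\ell$, rotate the coordinates about the center of $D$ so that $F$ is parallel to the $s$ axis. The angle is $O(\ee^{-\delta\ell/2})$, so \eqref{hyp} is preserved. In both cases
\[
\int_{I_s}u_su_t\,dt=O(\ee^{-2.6m}).
\]

Let $\chi$ be a cut-off function with bounded derivatives, supported in $D$ and equal to $1$ on $I_s$ for large $m$. Put $v=\chi u_s$. With norms in $L^2(dt)$, the differentiated equation and the last identity give
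\[
-v_{ss}+\mathcal Av=f,\qquad\norm f+|\langle v,H'\rangle|\le C\ee^{-\delta m/2}\norm v+C\ee^{-1.3m}.
\]
On the complement of $H'$, the Green's function of $-\partial_s^2+\mathcal A$ has norm at most $C\ee^{-\omega|s-s'|}$. Starting from $\norm v\le C$, finitely many iterations yield $\norm v\le C\ee^{-\omega m}$.

Hence $f$ and $\langle v,H'\rangle$ are $O(\ee^{-\omega'm})$ for some $\omega'\in(\omega,1.3)$. So is the part of $v$ orthogonal to $H'$ and $\psi$, because $\mathcal A\ge2$ there. Solving the equation for $\langle v,\psi\rangle$ by variation of constants from $s=\ell/2$, we obtain
\begin{equation}\label{exp}
v=\bigl(a_1\ee^{-\omega s}-a_2\ee^{-\omega(\ell-s)}\bigr)\psi+O(\ee^{-\omega'm})
\end{equation}
with bounded $a_1,a_2$. By $H^2$ estimates on unit strips, \eqref{exp} may be differentiated once in $s$. This proves (a). Since the remainder is uniform, $a_i\to a(u_i)$ in (b).

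Let $P=u_t-(1-u^2)/\sqrt2$. Then $(-\partial_t+\sqrt2u)P=u_{ss}$, and
\[
|F|=\int_{I_{\ell/2}}\bigl(\tfrac12u_t^2+W(u)-\tfrac12u_s^2\bigr)+O(\ee^{-1.3\ell})
=\sigma+\tfrac12\norm{\chi P}^2-\tfrac12\norm v^2+O(\ee^{-1.3\ell}).
\]
At $s=\ell/2$, \eqref{exp} and \eqref{fact} give
\[
\ee^{\omega\ell/2}v=(a_1-a_2)\psi+o(1),\qquad
\ee^{\omega\ell/2}\chi P=-\omega^{-1}(a_1+a_2)B\psi+o(1).
\]
As $\norm{B\psi}=\omega$, (b) follows.
\end{proof}

\begin{lemma}\label{pos}
Let $U$ be a junction with four ends whose angles are within one degree of a right angle. Then $a(U)>0$ on each end.
\end{lemma}

\begin{proof}
Use coordinates $(s,t)$ in which $U\to H(t)$ as $s\to\infty$. By \eqref{bulk}, \eqref{hyp} holds. Let $U_o$ and $U_{ev}$ be the odd and even parts of $U$ in $t$.

By Modica's inequality, $H^{-1}(U)$ is $1$-Lipschitz. Among intervals of length $2t$, the centered one gives the largest increment of $H$. Hence $|U_o|\le H(t)$ for $t>0$. The function $w=H-U_o\ge0$ vanishes at $t=0$, and a direct computation gives
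\[
(-\partial_s^2+\mathcal A)w=w^2(2H+U_o)+3U_oU_{ev}^2 .
\]
For $t>0$ and large $s$ the right side is nonnegative. This is clear where $U_o\ge0$. Where $U_o<0$, $t$ must be large, and $|U_o|+|U_{ev}|\le1$ bounds the right side below by $H^3-4/9$.

Thus $b(s)=\int_0^\infty w\psi\,dt\ge0$ satisfies $-b''+\omega^2b\ge0$ for large $s$, and it tends to zero. It cannot vanish for all large $s$. Otherwise $w=0$ and $U_{ev}=0$ there, and $U=H(t)$ by analyticity. By comparison, $\liminf\ee^{\omega s}b(s)>0$.

On the other hand $b'=-\frac12\int_\R U_s\psi\,dt$. The range $\frac{13}{14}s\le|t|\le2s$ contributes $o(\ee^{-\omega s})$ by \eqref{bulk}. So does $|t|\ge2s$, since $|\psi|\le C\ee^{-|t|/\sqrt2}$. Therefore $\ee^{\omega s}b(s)\to a(U)/2\omega$.
\end{proof}

\begin{proposition}\label{twin}
There is a nonempty open set $\mathcal O$ of balanced $8$-tuples, each of which is the tuple of directions of two regular junctions that have the same signs and are not translates of each other. The set may be chosen so that two directions are as close as we like to each of the four coordinate half-axes.
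\end{proposition}

\begin{proof}
\emph{Step 1: the net.} For small $\beta_1,\beta_2>0$ put
\[
n_1=(\beta_1,1),\quad n_2=(\beta_1,-1),\quad n_3=(1,\beta_2),\quad n_4=(1,-\beta_2).
\]
Let $G$ be the union of the four lines
\[
n_1\cdot y=z_1,\qquad n_2\cdot y=z_1,\qquad n_3\cdot y=z_2,\qquad n_4\cdot y=-z_2 .
\]
It has six vertices, eight segments and eight rays. Its bounded faces are a quadrilateral and two long triangles, which stand on the right side $e_1$ and the top side $e_2$ of the quadrilateral. These sides have lengths
\[
\ell_1=k_1(z_1-\beta_1z_2),\qquad\ell_2=k_2(z_2-\beta_2z_1),
\]
where $k_1,k_2$ depend only on $\beta_1,\beta_2$ and are close to $2$. The opposite sides have the greater lengths $k_1(z_1+\beta_1z_2)$ and $k_2(z_2+\beta_2z_1)$.

Choose $z_1,z_2$ so that $\ell_1=\ell_2=2$. As $\beta_1,\beta_2\to0$, the lines tend to $y_1=\pm1$, $y_2=\pm1$. By Lemma \ref{open} we can fix small $\beta_1,\beta_2$ such that all angles of $G$ lie in $\Theta$. Assign a regular junction to each vertex.

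\emph{Step 2: the fluxes.} Let $\epsilon=\ee^{-2\omega L}$. Apply Proposition \ref{glue} with $q=Q/L$, where $Q$ is bounded and vanishes at one vertex. Give the rays balanced directions $\tau_e+\epsilon\theta_e$ with $\theta$ bounded. On the segments write
\[
F_e=(\sigma+\mu_e)(\tau_e\cos\vartheta_e+\nu_e\sin\vartheta_e).
\]
We claim that, as $L\to\infty$,
\begin{equation}\label{asy}
\begin{aligned}
L|w_e|\vartheta_e&=\nu_e\cdot(DQ)_e+r_e+o(1),\\
\mu_{e}/\epsilon&=C_e\exp\bigl(-\omega\tau_e\cdot(DQ)_e\bigr)+o(1)&&(e=e_1,e_2),\\
\mu_e/\epsilon&=o(1)&&(e\neq e_1,e_2),
\end{aligned}
\end{equation}
with constants $C_e>0$.

The first line is Proposition \ref{glue}(a). For the others, apply Lemma \ref{edge} along the image under $\Phi_e$ of the axis. We use the whole of each side of the quadrilateral. On each of the other four segments we use the piece of length $2.1L$ next to the quadrilateral. Since $\beta_1,\beta_2$ are small and $\frac{15}{16}\cdot1.05<1$, the points of $D$ are at distance $|t|+O(1)$ from $LG$. So \eqref{hyp} follows from the construction and \eqref{bulk}.

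We take the points chosen in the faces at distance at least $0.92$ from $G$. By convexity, the ends of $I_{\ell/2}$ can be joined to them by paths at distance at least $0.9L$ from $LG$. Thus the flux in Lemma \ref{edge} differs from $F_e$ by $O(L\ee^{-2.52L})=o(\epsilon)$. Lemmas \ref{edge} and \ref{pos} now give \eqref{asy}.

\emph{Step 3: balancing.} Consider the linear map of $\R^{10}$
\[
\mathcal DQ=\bigl((\nu_e\cdot(DQ)_e)_e,\ \tau_{e_1}\cdot(DQ)_{e_1},\ \tau_{e_2}\cdot(DQ)_{e_2}\bigr).
\]
It is invertible. Indeed, the quadrilateral is determined up to translation by the directions of its sides and two adjacent lengths, and the triangles are then determined by their directions.

Since the rays are balanced, it suffices to solve \eqref{bal} at five vertices. The part of these equations that is linear in $(\sigma\vartheta,\mu_{e_1},\mu_{e_2})$ is given by $-\mathcal D^T$. Hence \eqref{bal} is equivalent to
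\begin{equation}\label{red}
(\vartheta,\mu_{e_1},\mu_{e_2})=\epsilon\,\mathcal B\theta+\mathcal E,\qquad|\mathcal E|\le C|\vartheta|^2+o(\epsilon),
\end{equation}
with a fixed linear map $\mathcal B$.

Let $\theta^*$ equal $n_1$, $n_2$, $-\beta_1n_3$, $-\beta_1n_4$ on both rays of the first, second, third and fourth line, respectively. These vectors are normal to the rays and add up to zero. Let $\mu_1^*,\mu_2^*$ be the last two components of $\mathcal B\theta^*$. Test the linearized equations with the motion of the vertices produced by varying $z_1$ and $z_2$. This gives $\mu_1^*\dot\ell_1+\mu_2^*\dot\ell_2=4\sigma\dot z_1$, that is,
\[
k_1\mu_1^*=\frac{4\sigma}{1-\beta_1\beta_2},\qquad k_2\mu_2^*=\beta_1k_1\mu_1^* .
\]
Both numbers are positive. Fix $r>0$ such that the last two components of $\mathcal B\theta$ stay positive for $|\theta-\theta^*|\le r$. For large $L$, the balanced tuples $\tau+\epsilon\theta$ with $|\theta-\theta^*|<r$ form a nonempty open set $\mathcal O_L$.

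For such a tuple, replace $\mathcal E$ by $\lambda\mathcal E$ in \eqref{red}, with $0\le\lambda\le1$, and let $\mathcal DQ$ range over a large fixed cube. Since $\vartheta=O(1/L)$, every solution has $\vartheta=O(\epsilon)$ and $\mathcal E=o(\epsilon)$. By \eqref{asy}, no solution lies on the boundary of the cube when $L$ is large. For $\lambda=0$ the equations, scaled as in \eqref{asy}, are uniformly close to ten uncoupled monotone equations, each with an interior zero. The Brouwer degree is therefore $\pm1$. So every tuple in $\mathcal O_L$ belongs to a junction.

\emph{Step 4: regularity.} View the left side of \eqref{bal} as a function of $q$ and of the balanced directions, with values in the systems of forces that have sum zero. By Proposition \ref{glue}(b), its derivative converges as $L\to\infty$ to the derivative of the corresponding map with $\mathcal R=0$ at $\xi=0$.

This limit is onto. To see this, let $\dot q$ annihilate its range. Varying $q$ gives $\nu_e\cdot(D\dot q)_e=0$ on all segments. Varying the directions gives a constant vector $z$ such that $\nu_e\cdot(\dot q_p-z)=0$ on all rays. So $\dot q_p-z$ is tangent to both lines through $p$, and $\dot q$ is constant.

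By Sard's theorem and Proposition \ref{glue}(c), the junctions of Step 3 are regular for almost every tuple in $\mathcal O_L$.

\emph{Step 5: reflection.} The reflection $y_2\mapsto-y_2$ preserves the set of directions of $G$, the signs at infinity and $\theta^*$. So it preserves $\mathcal O_L$. Almost every tuple in $\mathcal O_L$ thus belongs to two regular junctions with the same signs. One comes from Step 3, and the other is the mirror image of a junction from Step 3.

After division by $L$, their asymptotic lines are close to $G$ and to the mirror image of $G$. These two arrangements share the first two lines, which are not parallel, but they do not share the other two. Hence the junctions are not translates when $L$ is large. By Lemma \ref{open}, all this persists on a neighborhood $\mathcal O$ of one such tuple.
\end{proof}

\section{A rigid periodic net}\label{sec_net}

On a net with lattice $\Gamma$, a \emph{Bloch wave} is a $\mathbb C^2$-valued function $q$ on the vertices with $q_{p+\gamma}=\ee^{ik\cdot\gamma}q_p$ for $\gamma\in\Gamma$, where $k\in\R^2$.

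\begin{proposition}\label{net}
There are $\tau\in\mathcal O$ and a periodic net $G$ with three kinds of vertices: black vertices with directions $\tau$, which form the lattice $\Gamma$; white vertices with directions $-\tau$; and crossings of two lines at angles in $\Theta$. All Bloch waves satisfy
\begin{equation}\label{korn}
\sum_e|(Dq)_e|^2\le C\sum_e|\nu_e\cdot(Dq)_e|^2,
\end{equation}
where the sums run over one period.
\end{proposition}

\begin{proof}
\emph{Step 1: the edge vectors.} The angle between two given directions is a submersion on $\mathcal O$. After shrinking $\mathcal O$, we may assume that all these angles lie in $\Theta$. In particular no two directions are parallel.

Identify $\R^2$ with $\mathbb C$. There is $\tau\in\mathcal O$ with $\sum\tau_j^3\ne0$. Otherwise Lagrange multipliers would give $\tau_j^3=a\tau_j+b/\tau_j$ for all $j$, and a quartic would have eight roots.

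Number the directions cyclically, with $\tau_1,\tau_2$ near the positive $y_1$ axis. There are positive multiples $w_j$ of $\tau_j$ such that
\begin{equation}\label{par}
w_1+w_3=w_2+w_4,\qquad w_5+w_7=w_6+w_8;
\end{equation}
for instance, let these sums be $(1,1)$ and $(-1,-1)$. Under $w\mapsto w+\epsilon\bar w$, the first variation of $\sum w_j/|w_j|$ is $-\frac12\bar\epsilon\sum\tau_j^3$. By the implicit function theorem, any eight vectors close to the $w_j$ are carried by a linear map to vectors whose directions are balanced and lie in $\mathcal O$. Move the $w_j$ slightly, keeping \eqref{par}, so that no three of these points are collinear and their first coordinates are distinct.

For large $N$, choose integers $x_j$ that satisfy the relations \eqref{par}, with $x_j/N$ close to the first coordinate of $w_j$ and
\[
(x_j)\equiv(0,0,1,1,0,0,1,1)\pmod 6 .
\]
For much larger $N'$, choose integers $x_j'$ that satisfy the same relations, with $x_j'/N'$ close to the second coordinate and
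\[
(x_j')\equiv(0,1,3,2,0,1,3,2)\quad\Bigl(\text{mod }6\prod_{i<j}|x_i-x_j|\Bigr).
\]
No three of the points $\gamma_j=(x_j,x_j')$ are collinear, and no three are congruent modulo a prime.

Take $b\in(0,1)^2$ with algebraically independent coordinates, and from now on let $w_j=b+\gamma_j$. A linear map sends these vectors to vectors with directions in $\mathcal O$. The properties that remain to be checked are invariant under linear maps, so we apply this map at the end.

\emph{Step 2: the net.} Let $\Gamma\subset\Z^2$ be generated by the differences $\gamma_i-\gamma_j$. Let $G$ be the union of the segments $[a,a+w_j]$ with $a\in\Gamma$. It is connected. The black points are $\Gamma$ and the white points are $\Gamma+w_1$. No $w_j$ is parallel to an integer vector, so the line through a segment contains no other black or white point.

Suppose that three segments have a common interior point $a_i+t_iw_i=a_j+t_jw_j=a_l+t_lw_l$. Then $i,j,l$ are distinct and
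\[
t_i=\frac{\det(a_j-a_i,\,b+\gamma_j)}{\det(\gamma_i-\gamma_j,\,b+\gamma_j)}
=\frac{\det(a_l-a_i,\,b+\gamma_l)}{\det(\gamma_i-\gamma_l,\,b+\gamma_l)} .
\]
The second equality holds identically in $b$. The denominators vanish on different lines, so both quotients are constant. Hence $t_i(\gamma_i-\gamma_j)$ and $t_i(\gamma_i-\gamma_l)$ are integer vectors, with $0<t_i<1$. Then $\gamma_i,\gamma_j,\gamma_l$ are congruent modulo a prime, which is false. So all other vertices are crossings of exactly two segments.

\emph{Step 3: rigidity.} Suppose that \eqref{korn} fails. Then there are Bloch waves $q^n$ for which the left side equals $1$ and the right sum tends to zero. Their wave vectors $k_n$ may be assumed to converge modulo the dual lattice. Passing to the limit, after subtracting constants if $k_n\to0$, we find a nonconstant $q$ with $\nu_e\cdot(Dq)_e=0$ on all edges. Either $q$ is a Bloch wave with a nontrivial character, or
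\begin{equation}\label{aff}
q_{p+\gamma}=q_p+(k\cdot\gamma)\zeta,\qquad k\in\R^2\setminus\{0\},\quad\zeta\in\mathbb C^2.
\end{equation}
Summing along a segment gives $\det(w_j,q_{w_j}-q_0)=0$. The value of $q$ at a crossing is determined by its values at the black and white points. So it suffices to show that these values are all equal.

In the first case, let $\zeta=q_0$, $\zeta'=q_{w_1}$ and $\lambda_j=\ee^{ik\cdot(\gamma_j-\gamma_1)}$. Then
\[
\det(w_j,\zeta)=\lambda_j\det(w_j,\zeta').
\]
The real quadratic forms $|\det(w,\zeta)|^2$ and $|\det(w,\zeta')|^2$ agree on eight lines, so they coincide. Factoring them shows that $\zeta'$ is a unimodular multiple of $\zeta$ or of $\bar\zeta$. Assume $\zeta\neq0$.

If $\zeta'$ is a multiple of $\zeta$, then at least seven of the $\lambda_j$ are equal. By \eqref{par} all eight are equal, and the character is trivial, a contradiction. Otherwise $w\mapsto\det(w,\zeta)$ is a real linear isomorphism onto $\mathbb C$. So the arguments $\phi_j$ of $\det(w_j,\zeta)$, $1\le j\le4$, are strictly monotone, with $|\phi_4-\phi_1|<\pi$. Now $\lambda_j$ is a constant times $\ee^{2i\phi_j}$, and $\lambda_1\lambda_3=\lambda_2\lambda_4$. Thus $(\phi_2-\phi_1)+(\phi_4-\phi_3)\in\pi\Z$, which is impossible. Hence $\zeta=\zeta'=0$.

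In case \eqref{aff}, $q_{w_j}-q_0=(k\cdot w_j)\zeta+\zeta'$ with $\zeta'$ independent of $j$. The polynomial $(k\cdot w)\det(w,\zeta)+\det(w,\zeta')$ vanishes at $0$ and at all $w_j$. If $\zeta\ne0$, then $-b$ and the $\gamma_j$ lie on a conic. But five of the $\gamma_j$ determine this conic, so it has rational coefficients. This contradicts the choice of $b$. So $\zeta=0$, and then $\zeta'=0$.
\end{proof}

The lattice $2\Gamma$ preserves the signs of the faces. By orthogonal decomposition, \eqref{korn} also holds for its Bloch waves. We identify $2\Gamma$ with $\Z^2$. A field of vectors on the edges then becomes a function $\Z^2\to\R^n$. Let
\[
\mathsf A_e=\frac\sigma{|w_e|}\,\nu_e\otimes\nu_e ,
\]
which is the derivative of $\sigma w/|w|$ at $w_e$.

\begin{lemma}\label{mult}
For each periodic edge field $f$, the equation $D^*(\mathsf ADq+f)=0$ has a solution with the same periods, unique up to a constant. The map $K\colon f\mapsto Dq$ is a Fourier multiplier, and
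\begin{equation}\label{sym}
|\nabla^j\hat K(k)|\le C_j|k|^{-j}\qquad\text{for }j\ge0,\ k\in[-\pi,\pi]^2\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
Solvability and the bound for $j=0$ follow from \eqref{korn}. For $k\neq0$,
\[
\hat K(k)=-\hat D(k)\bigl(\hat D(-k)^T\mathsf A\hat D(k)\bigr)^{-1}\hat D(-k)^T .
\]
Since $G$ is connected, $|k||q|\le C|\hat D(k)q|$. For complex $k'$ with $|k'-k|\le\epsilon|k|$, it follows that $|\hat D(k')q-\hat D(k)q|\le C\epsilon|\hat D(k)q|$. For small $\epsilon$ the coercivity in \eqref{korn} persists, and $\hat K$ is holomorphic and uniformly bounded on this ball. Cauchy's estimates give \eqref{sym}.
\end{proof}

\section{Selection of patterns}\label{sec_sel}

A \emph{pattern} is a function $\alpha\colon\Z^2\to\{0,1\}$. Let $N(\alpha,\xi)\colon\Z^2\to\R^n$ be defined for periodic $\alpha$ and $\xi$, and commute with shifts. Assume that $|N|\le\eta$ and
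\begin{multline}\label{lip}
|N(\alpha,\xi)-N(\alpha',\xi')|(z)\\
\le\sum_{z'}\ee^{-c_0|z-z'|}\bigl(\kappa|\xi-\xi'|(z')+\eta|\alpha-\alpha'|(z')\bigr).
\end{multline}
For small $\kappa$, the contraction principle in $\ell^2$ of a period gives a unique periodic solution $\xi_\alpha$ of
\[
\xi=KN(\alpha,\xi).
\]
We need a pointwise bound on $\xi_\alpha$ that does not depend on the period. A singular integral such as $K$ need not be bounded on $\ell^\infty$, so we discard some patterns. The selection by nested blocks is in the spirit of the construction of strictly ergodic systems with positive entropy \cite{Gr}.

\begin{proposition}\label{select}
For each $M\ge1$ there are $\kappa_0,C_0>0$, depending only on $K$, $c_0$ and $M$, with the following property. Let $\kappa\le\kappa_0$, and let $\Gamma'\subset\Z^2$ be a lattice with a fundamental parallelogram $P$ of area $|P|\ge(\diam P)^2/M$. Then at least $2^{|P|/2}$ of the $\Gamma'$-periodic patterns satisfy $\sup|\xi_\alpha|\le C_0\eta$.
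\end{proposition}

\begin{proof}
For periodic $f$, let $\bar f$ be its mean and $f_Q$ its average over a square $Q$. Put
\[
[f]=\sup_S\ (1+\diam S)^{-7/4}\Bigl|\sum_S(f-\bar f)\Bigr|,
\]
where $S$ runs over the rectangles with sides parallel to the axes. This number is finite.

\emph{Step 1.} Split $\hat K$ smoothly into pieces supported where $|k|$ is of order $2^{-j}$, $j\ge0$. By \eqref{sym}, the differences of order $i\le2$ of their kernels $K_j$ are bounded by $C2^{-(2+i)j}(1+2^{-j}|z|)^{-4}$. Let $E$ be $\Z^2$ or the complement of a square. Summation by parts in both variables, on rectangles of size at most $2^j$, gives
\[
|K_j*((f-\bar f)\mathbf 1_E)|(z)\le C[f]\,2^{-j/4}\bigl(1+2^{-j}\dist(z,E)\bigr)^{-1}.
\]
The sum over $j$ of the right side is at most $C[f](1+\dist(z,E))^{-1/4}$. In particular,
\begin{equation}\label{supb}
\sup|Kf|\le C([f]+|\bar f|).
\end{equation}

Let $Q$ be a square of side $l$. Split $f-\bar f$ into its parts inside and outside $Q$. Use the $\ell^2$ bound on $K$ for the first part and the estimate above for the second. Since $l|\bar f|\le\norm f_{\ell^2(Q)}+Cl^{3/4}[f]$, we obtain
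\begin{equation}\label{loc}
\norm{Kf}_{\ell^2(Q)}\le C\norm f_{\ell^2(Q)}+Cl^{3/4}[f].
\end{equation}

\emph{Step 2.} Let two periodic patterns $\alpha,\alpha'$ agree on $Q$. Put $f=N(\alpha,\xi_\alpha)$, $f'=N(\alpha',\xi_{\alpha'})$ and $g=f-f'$. Then $\xi_\alpha-\xi_{\alpha'}=Kg$. By \eqref{lip} and \eqref{supb},
\[
\norm g_{\ell^2(Q)}\le C\kappa\norm{Kg}_{\ell^2(Q)}+C(\eta+\kappa[g])l^{1/2}.
\]
For small $\kappa$, this and \eqref{loc} imply
\begin{equation}\label{comp}
|f_Q-f'_Q|\le C\bigl(\eta+\kappa[f]+\kappa[f']\bigr)l^{-1/4}.
\end{equation}

\emph{Step 3.} A \emph{block of level $j$} is a pattern on a square of side $2^j$. To a block we attach the function $f=N(\alpha,\xi_\alpha)$ of its periodic extension $\alpha$. We define families $\mathcal P_j$ of blocks and vectors $m_j$ such that
\begin{equation}\label{mean}
|\bar f-m_j|\le C\eta2^{-j}\quad\text{for all blocks in }\mathcal P_j .
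\end{equation}
For $j\le j_0$, take all blocks and $m_j=0$. For $j>j_0$, consider the blocks made of four members of $\mathcal P_{j-1}$. Their means $\bar f$ lie in a ball of radius $\eta$, which is covered by $2^{C_nj}$ balls of radius $\eta2^{-j}$. Let $\mathcal P_j$ be the blocks whose mean lies in the most popular ball, and let $m_j$ be its center.

Then $\log_2|\mathcal P_j|\ge4\log_2|\mathcal P_{j-1}|-C_nj$. Given $\epsilon>0$, we can therefore fix $j_0$ so that
\[
\log_2|\mathcal P_j|\ge(1-\epsilon)4^j\quad\text{for all }j.
\]
The number $\epsilon$ will depend only on $M$, and constants may now depend on $j_0$.

Let $B_j$ be the largest value of $[f]$ over $\mathcal P_0,\dots,\mathcal P_j$. In the periodic extension of a block of $\mathcal P_j$, every dyadic square $Q$ of level $i\le j$ carries a block of $\mathcal P_i$. By \eqref{comp} and \eqref{mean},
\[
|f_Q-m_i|\le C(\eta+\kappa B_j)2^{-i/4}.
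\]
Averaging over the four quarters of a square gives the same bound for $|m_{i+1}-m_i|$ when $i<j$. It then holds for $|m_i-m_j|$ and for $|f_Q-\bar f|$. On larger dyadic squares, $f_Q=\bar f$.

The lattice points of a convex set of diameter $r\ge1$ split into maximal dyadic squares, at most $Cr2^{-i}$ of which have level $i$. Since
\begin{equation}\label{whit}
\sum_{2^i\le 2r}r2^{-i}\,4^i\,2^{-i/4}\le Cr^{7/4},
\end{equation}
we conclude that $B_j\le C(\eta+\kappa B_j)$. For small $\kappa$ this gives
\begin{equation}\label{good}
B_j\le C\eta,\qquad|m_i-m_j|\le C\eta2^{-i/4}\quad(i\le j).
\end{equation}

\emph{Step 4.} Place $P$, taken half open, in a square of side $2^j\le C\diam P$. The blocks of $\mathcal P_j$ have at least $2^{|P|-\epsilon4^j}$ different restrictions to $P$. This is at least $2^{|P|/2}$ if $\epsilon$ is small in terms of $M$.

Extend such a restriction $\Gamma'$-periodically to a pattern $\alpha$, and let $f=N(\alpha,\xi_\alpha)$. By \eqref{comp}--\eqref{good}, every convex $S\subset P$ satisfies
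\[
\Bigl|\sum_S(f-m_j)\Bigr|\le C(\eta+\kappa[f])(1+\diam S)^{7/4}.
\]
The case $S=P$ shows that $m_j$ may be replaced by $\bar f$.

Now split a rectangle of diameter $r$ along the translates of $P$. Whole translates contribute zero to $\sum(f-\bar f)$. There are at most $C(1+r2^{-j})$ other pieces, each of diameter at most $C\min(r,2^j)$. Hence $[f]\le C(\eta+\kappa[f])$, and so $[f]\le C\eta$. The proposition follows from \eqref{supb}.
\end{proof}

\section{Passing from steady states to traveling waves}\label{sec_lim}

The proof of the next lemma uses the Conley index of Galerkin approximations, as in \cite{FSV}.

\begin{lemma}\label{wave}
Let $v$ be a critical point of $J$ such that $\partial_1v,\partial_2v$ is a basis of $\ker J''[v]$. Then for every $c>0$, $v$ is a limit of a traveling front with speed $c$.
\end{lemma}

\begin{proof}
Norms and distances are those of $L^2(T_R)$. Let $\mathcal V$ be the two dimensional torus formed by the translates of $v$. Let $J_n$ be the restriction of $J$ to trigonometric polynomials of degree at most $n$.

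Apply the implicit function theorem on a slice transversal to $\mathcal V$, and use the translation invariance of $J_n$. For large $n$ we obtain a nondegenerate critical torus $\mathcal V_n$ of $J_n$, with $\mathcal V_n\to\mathcal V$. Critical points are bounded in every Sobolev norm, uniformly in $n$. So there is $r>0$, independent of $n$, such that $J$ and $J_n$ have no other critical points within distance $2r$ of $\mathcal V$.

Consider the flow of
\begin{equation}\label{gal}
u''+cu'=\nabla J_n[u].
\end{equation}
The function $J[u]-\frac12\norm{u'}^2$ has derivative $c\norm{u'}^2$, so the limit sets of bounded orbits consist of equilibria. Also
\[
\bigl(\partial_x^2+c\partial_x\bigr)\tfrac12\norm u^2=\norm{u'}^2+\norm{\nabla u}^2+\int_{T_R}u^4-\norm u^2 .
\]
By the maximum principle, bounded orbits satisfy $\norm u\le R$. Integrating this identity against a cut-off function bounds them in $H^1$ on unit pieces of the channel. Since $H^1\subset L^6$ in three dimensions, elliptic estimates then give bounds in all Sobolev norms, uniformly in $n$.

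The bound $\norm u\le R$ persists along the linear homotopy from $J_n$ to $\frac12\norm u^2$. So the compact set $S_n$ of all bounded orbits has the Conley index of a hyperbolic equilibrium \cite{Co}, whose $\Z_2$ homology has rank one. Since $c>0$, the torus of equilibria $\mathcal V_n$ is normally hyperbolic. Its index is the Thom space of its unstable bundle, whose homology has rank four. The index is additive on disjoint unions, so $\mathcal V_n$ is not open in $S_n$.

There are thus nonconstant bounded orbits that pass arbitrarily close to $\mathcal V_n$ in phase space. None of them stays within distance $r$ of $\mathcal V$ for all $x$, because the increasing function above would then have equal limits. Shift each orbit to an exit time from this neighborhood and pass to the limit. We obtain a bounded solution of \eqref{gal} such that $\dist(u(0),\mathcal V)=r$, and $\dist(u(x),\mathcal V)\le r$ on one of the half lines.

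Letting $n\to\infty$ gives a bounded solution $u$ of \eqref{te} with the same two properties. It depends on $x$, since no critical point is at distance $r$ from $\mathcal V$. One of its limit sets lies in $\mathcal V$.

Convergence at both ends follows by the argument of \cite{HJ}. As $J''\ge-1$, for small $\epsilon>0$ the function
\[
\mathcal H=J[u]-\tfrac12\norm{u_x}^2+\epsilon\langle J'[u],u_x\rangle
\]
satisfies $C\mathcal H'\ge(\norm{u_x}+\norm{J'[u]})^2$. Near a limit point $w$, Simon's inequality \cite{Si} states that $|J[u]-J[w]|^{1-\theta}\le C\norm{J'[u]}$ for some $\theta\in(0,\frac12]$. Hence $\norm{u_x}\le C\bigl|\partial_x|\mathcal H-J[w]|^\theta\bigr|$ there, and $u$ converges to $w$.

The two limits of $u$ have different energies, so $u$ is a front. After a translation in $y$, one of its limits is $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We start with (i). Let $G$ be the net of Proposition \ref{net}, and let $U^0,U^1$ be the two junctions that Proposition \ref{twin} gives for its directions $\tau$. Given a pattern $\alpha$, assign $\pm U^{\alpha(p)}$ to each $p\in2\Gamma\cong\Z^2$. Assign $\pm U^0$ to the other black vertices, $\pm U^0(-\,\cdot)$ to the white ones, and fixed regular junctions to the crossings. The signs are dictated by the faces.

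Let $L$ be large and $R$ much larger than $L^2$. Choose $g_1,g_2\in2\Gamma$ nearest to $(R/L,0)$ and $(0,R/L)$. They span a lattice $\Gamma'$ as in Proposition \ref{select}, with $M$ independent of $L$ and $R$, and with $|P|$ comparable to $R^2/L^2$. There is a matrix $\mathsf E$ with $|\mathsf E|\le CL/R\le1/L$ and $L(I+\mathsf E)\Gamma'=R\Z^2$.

Apply Proposition \ref{glue} with the displacements $\mathsf Ep+q_p$, where $\xi=Dq$ is periodic and $|\xi|\le L^{-1/2}$. Define $N$ by
\[
F_e=\sigma\tau_e+\mathsf A_e\xi_e+N_e(\alpha,\xi).
\]
By Taylor's formula and Proposition \ref{glue}(b), $|N|\le\eta$ and \eqref{lip} hold with
\[
\eta=C/L,\qquad\kappa=CL^{-1/2}.
\]
For $z=0$, the right side of \eqref{lip} is a metric on the pairs $(\alpha,\xi)$. Extend each component of $N(\alpha,\xi)(0)$ to all periodic pairs as a Lipschitz function for this metric, and truncate it at $\pm\eta$. Then define $N$ at the other points by shifts. This changes only the constant $C$.

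For large $L$, Proposition \ref{select} gives $2^{|P|/2}$ patterns with
\[
|\xi_\alpha|\le C/L<L^{-1/2}.
\]
By Lemma \ref{mult}, $\xi_\alpha=Dq$ with $q$ periodic under $\Gamma'$. So $\xi_\alpha$ lies in the original domain of $N$, and $D^*(\mathsf A\xi_\alpha+N)=0$. As $G$ is balanced, this is \eqref{bal}. We obtain a solution $u_\alpha$ of \eqref{b} on $T_R$.

A periodic solution of the linearization of \eqref{bal} satisfies $D\dot q=K\,\partial_\xi N\,D\dot q$. Since $\kappa$ is small, $D\dot q=0$. By Proposition \ref{glue}(c), the kernel of $J''[u_\alpha]$ is spanned by $\partial_1u_\alpha$ and $\partial_2u_\alpha$. These are independent, because $u_\alpha$ is close to a junction near each vertex.

It remains to separate the solutions. Translates of a junction that go to infinity accumulate only at one dimensional layers and at $\pm1$. Also, none of $\pm U^0,\pm U^1$ is a translate of another junction that we have used. By compactness there are $r,\delta_0>0$, independent of $L$, with the following property. Suppose that $U\in\{\pm U^0,\pm U^1\}$ is $3\delta_0$-close on $B_r$ to a layer, to $\pm1$, or to a translate of one of our junctions. Then that function is $U(\cdot+z)$ with $|z|\le r$.

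Fix $L$ so large that, on every ball of radius $r$, each $u_\alpha$ is $\delta_0$-close to a layer, to $\pm1$, or to some $U_p(\cdot-P_p)$. We also require the last alternative on $B_r(P_p)$. Suppose that $\norm{u_\alpha-u_{\alpha'}(\cdot+z)}_{L^\infty}<\delta_0$. Then for each black $p$ there is a black $p'$ with $U'_{p'}=U_p$ and $|P'_{p'}-z-P_p|\le r$. Since the strains and $r/L$ are small, $p'-p$ is the same for neighboring points of $\Gamma$, and hence constant. So the assignment for $\alpha'$ on the black vertices is a shift of the one for $\alpha$.

This leaves at most $4|P|$ possibilities for $\alpha'$. We can therefore select $2^{|P|/2}/(4|P|)$ solutions that are separated as in (i). As $L$ is fixed, this number exceeds $\ee^{hR^2}$ for some $h>0$ and all large $R$.

Lemma \ref{wave} applies to each of these solutions. A front has only two limits, so (ii) follows. Finally, (i) gives $\mathcal N(\delta_0,R)\ge\ee^{hR^2}$, which proves (iii).
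\end{proof}

\end{document}
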